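\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{trm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm m}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Jet schemes and log resolutions of Schubert varieties]
{Jet schemes, Murphy's law and log resolutions of Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

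\begin{abstract}
We show that Schubert varieties have no characteristic-free embedded resolution of singularities. More precisely, for every prime $p$ we construct a Schubert variety of type $A$ such that no log resolution of its embedding into the flag variety has good reduction at $p$. We also show that log resolutions of all Schubert varieties over $\overline{\bF}_p$ would make every variety over $\overline{\bF}_p$ stably birational to a smooth proper one. Both results follow from a universality theorem: every singularity of finite type over $\bZ$ occurs on a jet scheme of a Schubert variety.
\end{abstract}

\maketitle

\section{Introduction}
Schubert varieties are among the best understood singular varieties. They are normal and Cohen--Macaulay in every characteristic, and the Bott--Samelson--Demazure construction resolves them over the integers (\cite{BK05,Dem74}). Much less is known about their embeddings into flag varieties. Invariants of such an embedding, such as its multiplier ideals and its zeta functions, are computed from a log resolution, and the Bott--Samelson--Demazure construction does not provide one. In this paper we consider the problem of finding log resolutions of all Schubert varieties by a construction which is independent of the characteristic.

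Let $X$ be a closed subvariety of a smooth variety $F$. A \emph{log resolution} of $(F,X)$ is a proper birational morphism $f\colon\widetilde F\to F$ from a smooth variety, together with a simple normal crossings divisor $\bigcup E_i$ on $\widetilde F$, such that the inverse image of the ideal of $X$ and the Jacobian ideal of $f$ are of the form
\[
\mathcal O\big(-\textstyle\sum a_iE_i\big)\quad\text{and}\quad \mathcal O\big(-\sum b_iE_i\big).
\]
Its \emph{strata} are the connected components of the intersections of the $E_i$. Log resolutions exist in characteristic zero \cite{Hir64}.

For generic determinantal varieties the complete collineations give a log resolution over $\bZ$ \cite{Vai84}. The jet schemes of these varieties are studied in \cite{Doc13,KS05}. Docampo and Nigro \cite{DN17} extended the use of arcs to Schubert varieties in Grassmannians, where the orders of contact are governed by plane partitions. One might expect a similar combinatorial picture for all Schubert varieties. We show that there is none.

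For $w\in S_d$ let $X_w\subset\Fl_d$ be the corresponding Schubert scheme over $\bZ$, and let $J_m(X_w)$ be its scheme of $m$-jets. Our main result is the following.

\begin{trm}\label{trm:1}
Let $Y$ be an affine scheme of finite type over $\bZ$. For every sufficiently large $m$ there is a permutation $w$ such that, over $\bZ[\frac1{m+1}]$, the scheme $J_m(X_w)$ has an open subscheme isomorphic to the product of $Y$ and a split torus.
\end{trm}

Two consecutive values of $m$ cover all primes. Hence the jet schemes of Schubert varieties satisfy Murphy's law in the sense of Vakil \cite{Vak06}. As usual, the source of universality is Mn\"ev's theorem \cite{Laf03,LV13,Mne88}. The closest earlier result known to us is due to Billey and Vakil \cite{BV08}, who proved Murphy's law for schemes of several flags in prescribed relative position. Theorem~\ref{trm:1} concerns a single irreducible Schubert variety, and most of the work goes into encoding an arbitrary configuration of points and lines by one permutation and one order of contact.

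The first consequence restricts the geometry of all log resolutions.

\begin{trm}\label{trm:2}
Let $k$ be an algebraically closed field and let $Y$ be a variety over $k$ which is defined over the algebraic closure of the prime field. There is a permutation $w$ such that every log resolution of $(\Fl_d,X_w)$ over $k$ has a stratum which is stably birational to $Y$.

In particular, if all pairs $(\Fl_d,X_w)$ have log resolutions over $\overline{\bF}_p$, then every variety over $\overline{\bF}_p$ is stably birational to a smooth proper variety.
\end{trm}

As far as we know, this stable form of resolution of singularities is open. The second consequence solves the problem above in the negative.

\begin{trm}\label{trm:3}
For every prime $p$ there is a permutation $w\in S_d$, with $d=O(\log^3p)$, such that $(\Fl_d,X_w)$ has no log resolution over any discrete valuation ring of mixed characteristic $(0,p)$. In particular, it has no log resolution over $\bZ$.
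\end{trm}

Log resolutions over a base are defined in Section~\ref{sec:mixed}. We do not decide whether log resolutions of Schubert varieties exist over $\overline{\bF}_p$.

We end with a question. In our construction both the order $m$ and the number of steps of the flag which enter the rank conditions grow with $Y$. Does Murphy's law still hold when one of them is bounded?

Here is the plan of the paper. Section~\ref{sec:prelim} contains the facts on jet schemes and matrix Schubert varieties that we need. In Section~\ref{sec:incidence} we prove a convenient form of Mn\"ev's theorem. The permutation $w$ is constructed in Section~\ref{sec:construction}. Theorem~\ref{trm:1} is proved in Section~\ref{sec:murphy}, and Theorems~\ref{trm:2} and~\ref{trm:3} are deduced from it in Section~\ref{sec:log}.

\section{Jet schemes and Schubert varieties}\label{sec:prelim}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. The jet scheme of a scheme $X$ of finite type is defined by
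\[
J_m(X)(A)=X\big(A[t]/(t^{m+1})\big).
\]
Its formation commutes with products, open immersions and base change.

We write $X\rightsquigarrow X'$ if $X$ has an open subscheme isomorphic to $X'\times\Gm^e$ for some $e\ge0$. This relation is transitive. One has $X'\times G\rightsquigarrow X'$ whenever $G$ is a product of affine spaces, split tori, general linear groups and jet schemes of these.

\subsection{Matrix Schubert varieties}
A \emph{partial permutation} $w$ of size $k\times l$ is a set of positions in $[k]\times[l]$, called \emph{dots}, with at most one dot in each row and in each column. A row or column without a dot is \emph{empty}. The \emph{corner} $(i,j)$ of a matrix is its submatrix on $[i]\times[j]$. Let $r_w(i,j)$ be the number of dots in this corner.

The matrix Schubert variety $\overline X_w\subset\bA^{k\times l}$ is defined over $\bZ$ by the vanishing of the minors of size $r_w(i,j)+1$ of the corner $(i,j)$, for all $i$ and $j$. For each corner, the ideal of these minors is preserved by invertible lower triangular matrices acting on the left and by invertible upper triangular matrices acting on the right.

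For $w\in S_d$ the Schubert scheme $X_w\subset\Fl_d=B_-\backslash GL_d$ is the quotient of $\overline X_w\cap GL_d$. Over every field it is the usual reduced and irreducible Schubert variety \cite{Ful92}. The next lemma is standard (cf.\ \cite[Chapter~15]{MS05}).

\begin{lem}\label{lem:flag}
For every partial permutation $w$ of size $k\times l$ there is $\widetilde w\in S_{k+l}$ such that $X_{\widetilde w}$ has an open subscheme isomorphic to the product of $\overline X_w$ and an affine space.
\end{lem}
\begin{proof}
Append $k$ columns, and give the empty rows dots in the first new columns, in increasing order. Then append $l$ rows, with dots in the $l$ empty columns in increasing order. The resulting permutation satisfies
\[
r_{\widetilde w}(i,l+j)=\min\{i,\,r_w(i,l)+j\}\quad(i\le k),\qquad
r_{\widetilde w}(k+i,j)=\min\{j,\,r_{\widetilde w}(k,j)+i\}.
\]
So each new condition is either vacuous or follows from the conditions for $w$ by Laplace expansion. The matrices with ones on the antidiagonal and zeros below it form an open chart of $\Fl_{k+l}$, and the entries of the corner $(k,l)$ are among the coordinates of this chart.
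\end{proof}

\subsection{Slices}
Let $u$ be a partial permutation of size $N\times N$. A position is \emph{free} if there is no dot weakly to its left in its row and no dot weakly above it in its column. Let $\Sigma_u$ be the affine space of matrices with ones at the dots, arbitrary entries at the free positions and zeros elsewhere. This is a version of the slices of \cite{KL79,WY08}. We note that
\begin{equation}\label{eq:unit}
\text{the minor of $\sigma\in\Sigma_u$ on the rows and columns of any set of dots is $\pm1$.}
\end{equation}
Indeed, the submatrix becomes unitriangular when its columns are ordered by the rows of their dots.

\begin{lem}\label{lem:gauss}
There are an open subscheme $\Omega\subset\bA^{N\times N}$, a product $\Gamma$ of copies of $\bA^1$ and $\Gm$, and an isomorphism
\[
\Gamma\times\Sigma_u\longrightarrow\Omega,\qquad(g,\sigma)\longmapsto L(g)\,\sigma\,U(g),
\]
where $L$ and $U$ are morphisms to the groups of invertible lower and upper triangular matrices.
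\end{lem}
\begin{proof}
First treat the dots from top to bottom. At the dot $(i,j)$, require the entry to be invertible, scale row $i$ to make it one, and clear the entries below it by row operations. Row $i$ vanishes in the columns of the dots treated before, so these columns do not change.

Then treat the dots from left to right. At the dot $(i,j)$, clear each entry $(i,j')$ with $j'>j$ by subtracting a multiple of column $j$. We skip the columns $j'$ which have a dot above row $i$, since there the entry is already zero. Column $j$ vanishes below row $i$ and in the rows of the dots treated before in this second round. Hence all earlier normalizations are preserved.

Each elementary operation splits off one factor $\Gm$ or $\bA^1$, and the space which remains at the end is $\Sigma_u$.
\end{proof}

\subsection{Jets through the origin}
Large minors can force a jet to be centered at the zero matrix. For the underlying sets this is visible in the description of arcs on determinantal varieties in \cite{Doc13}. We need the statement for schemes.

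\begin{lem}\label{lem:origin}
Let $Z$ be a scheme of finite type over $\bZ[\frac1{m+1}]$, and let $M=M_0+tM_1+\dots+t^mM_m$ be a matrix over $\mathcal O_Z[t]/(t^{m+1})$ whose minors of size $m+1$ vanish. If $M_0=0$ and $\operatorname{rk}M_1\ge m+2$ at a point of $Z$, then $M_0=0$ on an open neighbourhood of this point.
\end{lem}
\begin{proof}
Let $\mathfrak a$ be the ideal generated by the entries of $M_0$. For a matrix $H$ let $\Phi(H)$ be the collection of derivatives at $\tau=0$ of the minors of size $m+1$ of $M_1+\tau H$. The coefficients of $t^m$ in the minors of $M$ give $\Phi(M_0)\equiv0$ modulo $\mathfrak a^2$. By Nakayama's lemma it is enough to show that $\Phi$ is injective over the residue field of the point.

Over this field we may assume that $M_1=\operatorname{diag}(I_q,0)$ with $q\ge m+2$. Suppose that $\Phi(H)=0$. If $i\ne j$, or if $i=j>q$, choose $T\subset[q]\setminus\{i,j\}$ with $m$ elements. The minor with rows $T\cup\{i\}$ and columns $T\cup\{j\}$ gives $H_{ij}=0$. The principal minors give $\sum_{i\in T}H_{ii}=0$ for all $T\subset[q]$ with $m+1$ elements. Hence $H_{11}=\dots=H_{qq}$ and $(m+1)H_{11}=0$, so $H=0$.
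\end{proof}

\section{Incidence schemes}\label{sec:incidence}

\begin{dfn}
Let $n\ge3$ and let $\eps=(\eps_{ab})$ be an $n\times n$ matrix of zeros and ones. The \emph{incidence scheme} $\cI(\eps)$ parametrizes vectors $\pi_1,\dots,\pi_n\in\bA^3$, called points, and linear forms $\lambda_1,\dots,\lambda_n$ on $\bA^3$, called lines, such that
\begin{itemize}
\item $\lambda_{n-2},\lambda_{n-1},\lambda_n$ are the three coordinate functions,
\item $\det(\pi_1,\pi_2,\pi_3)$ is invertible,
\item $\lambda_a(\pi_b)=0$ whenever $\eps_{ab}=1$.
\end{itemize}
\end{dfn}

Every finitely generated ring has an \emph{elementary presentation}. By this we mean finitely many generators $\xi_i$ and finitely many relations of the forms $\xi+\eta=\zeta$ and $\xi\eta=\zeta$, where each of $\xi,\eta,\zeta$ is a generator or $1$. To obtain one, write each relation as an equality of polynomials with nonnegative coefficients, add $1$ to both sides, and introduce a generator for each intermediate sum and product. The \emph{size} of the presentation is the total number of generators and relations.

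The following is a form of Mn\"ev's theorem \cite{Laf03,LV13,Mne88}. We do not need the points to be distinct, so von Staudt's constructions suffice.

\begin{prop}\label{prop:mnev}
For every affine scheme $Y$ of finite type over $\bZ$ there is a matrix $\eps$ with $\cI(\eps)\rightsquigarrow Y$. Its size $n$ is bounded by a linear function of the size of an elementary presentation of $\mathcal O(Y)$.
\end{prop}
\begin{proof}
Denote the coordinate functions by $x_1,x_2,x_3$. Require each of $\pi_1,\pi_2,\pi_3$ to lie on two coordinate lines, so that they are unit multiples of the standard basis vectors. Take a point $\pi_4$ with invertible coordinates. The diagonal torus acts on the points and on the lines other than $x_1,x_2,x_3$, and it preserves all incidences. After splitting off a factor $\Gm^3$ we may therefore assume that $\pi_4=(1,1,1)$. For each generator $\xi$ take a point $\mathsf A_\xi$ on the line $x_2=0$ whose last coordinate is invertible. It is a unit multiple of $(\xi,0,1)$, where $\xi$ is now a free coordinate.

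Each further point or line is required to be incident to two earlier lines or points. In each case the cross product of these two has an invertible coordinate. The new element is then a scalar multiple of the cross product, and we require the scalar to be invertible. This contributes a factor $\Gm$.

Joining $\pi_4$ to $\pi_1$ and to $\pi_2$ gives the lines $x_2=x_3$ and $x_1=x_3$. They meet the coordinate lines in the points $(0,1,1)$ and $\mathsf A_1=(1,0,1)$. For $\xi,\zeta$ among the generators and $1$ we construct:
\begin{itemize}
\item the line through $(0,1,1)$ and $\mathsf A_\xi$, and its intersection $\mathsf B_\xi=(\xi,-1,0)$ with $x_3=0$;
\item the line through $\pi_2$ and $\mathsf A_\xi$, and its intersection $\mathsf C_\xi=(\xi,1,1)$ with $x_2=x_3$;
\item the line $\mathsf L_{\xi,\zeta}$ through $\mathsf B_\xi$ and $\mathsf A_\zeta$, with equation $x_1+\xi x_2=\zeta x_3$;
\item the intersection $\mathsf D_\xi=(0,\xi,1)$ of $\mathsf L_{1,\xi}$ with $x_1=0$.
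\end{itemize}
Up to a unit, the incidence of $\mathsf C_\eta$ with $\mathsf L_{\xi,\zeta}$ is the equation $\xi+\eta=\zeta$, and the incidence of $\mathsf D_\eta$ with $\mathsf L_{\xi,\zeta}$ is the equation $\xi\eta=\zeta$. We impose one such incidence for each relation, and we keep only those lines $\mathsf L_{\xi,\zeta}$ which are used. Finally we add points or lines without incidences until their numbers agree.
\end{proof}

\section{The construction}\label{sec:construction}
From now on we fix an $n\times n$ matrix $\eps$ as above. Put
\[
W=2n^2,\qquad D=2nW+2n^2+n,
\]
choose any integer $m\ge2D$, and put $N=m+2n$ and $s=m+n+3$.

Let us first describe the idea. We consider jets $t\sigma$, where $\sigma$ is close to a partial permutation $u$. Suppose that a corner contains $c$ dots of $u$ and that its rank is required to be at most $c$. Then the entries of $\sigma$ in its empty rows and columns must vanish modulo $t^{m-c}$. Thus the dots let us prescribe different orders of vanishing for different entries. One more condition forces the matrix formed by the $n$ empty rows and columns of $u$ to have rank at most three. Its leading coefficients will be the numbers $\lambda_a(\pi_b)$. The boxes introduced below make these requirements compatible with the rank function of a single partial permutation.

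\subsection{The partial permutation \texorpdfstring{$u$}{u}}
For $a,b\in[n]$ put
\[
\gamma_{ab}=2(a-1)(b-1)+(a-1)+(b-1),\qquad k_{ab}=W-1-\eps_{ab}-\gamma_{ab}.
\]
Since $0\le\gamma_{ab}\le2n(n-1)$ and $\gamma_{a,b+1}\ge\gamma_{ab}+1$, we have
\begin{equation}\label{eq:k}
W>k_{a1}\ge k_{a2}\ge\dots\ge k_{an}\ge0.
\end{equation}

We divide the rows, from top to bottom, and the columns, from left to right, into groups
\[
R_0,\ R_1,\dots,R_n,\ R_\infty\qquad\text{and}\qquad C_0,\ C_1,\dots,C_n,\ C_{n+1},\ C_\infty .
\]
The groups $R_0$ and $C_0$ have $nW$ elements, $C_{n+1}$ has $n$ elements, and $R_\infty$ and $C_\infty$ have $m+n-D$ elements. For $a,b\in[n]$ the remaining groups are as follows.
\begin{itemize}
\item The group $R_a$ begins with rows $i^-_{a1},\dots,i^-_{an},h_a,l_a$, in this order. These are followed by $W$ \emph{plain} rows shuffled with rows $i^+_{an},\dots,i^+_{a1}$. The latter appear in the order just given, and exactly $k_{ab}$ plain rows of $R_a$ lie above $i^+_{ab}$. This is possible by \eqref{eq:k}.
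\item The group $C_b$ consists of columns $j^-_{1b},\dots,j^-_{nb},p_b$, then $W$ \emph{plain} columns, and then columns $j^+_{1b},\dots,j^+_{nb}$.
\end{itemize}
There are $N$ rows and $N$ columns in total. The dots of $u$ are given by
\begin{itemize}
\item the increasing bijections between the plain rows and $C_0$, between $R_0$ and the plain columns, between the rows $h_a$ and $C_{n+1}$, and between $R_\infty$ and $C_\infty$;
\item the two positions $(i^-_{ab},j^+_{ab})$ and $(i^+_{ab},j^-_{ab})$, for all $a,b\in[n]$.
\end{itemize}
So $u$ has $m+n$ dots, and $D$ of them lie outside $R_\infty\times C_\infty$. Its empty rows are the $l_a$ and its empty columns are the $p_b$. For $a,b\in[n]$ the block $R_a\times C_b$ contains only the two dots listed above. We write $c=r_u$. Unless we say otherwise, dots and free positions refer to $u$.

\subsection{The partial permutations \texorpdfstring{$v$ and $w$}{v and w}}
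Let $v$ be obtained from $u$ as follows. For all $a,b\in[n]$ replace the two dots in $R_a\times C_b$ by $(i^-_{ab},j^-_{ab})$ and $(i^+_{ab},j^+_{ab})$. Then delete the dots in the last $n$ rows. Define the \emph{box}
\[
\Theta_{ab}=\{(i,j):\ i^-_{ab}\le i<i^+_{ab},\ \ j^-_{ab}\le j<j^+_{ab}\}\subset R_a\times C_b,
\]
and call $(i^-_{ab},j^-_{ab})$ its \emph{apex}. Then $v$ has $m$ dots, and
\begin{equation}\label{eq:rv}
r_v(i,j)=\begin{cases}c(i,j)+1&\text{if $(i,j)$ lies in a box,}\\ \min\{c(i,j),m\}&\text{otherwise.}\end{cases}
\end{equation}

Let $w$ be the partial permutation of size $N\times(N+s)$ obtained from $v$ by giving its first $n+3$ empty rows dots in the columns $N+1,\dots,N+n+3$, in increasing order. We write a matrix of this size as $[M\,|\,B]$, where $M$ is square.

\begin{lem}\label{lem:w}
The scheme $\overline X_w$ is defined by the condition $M\in\overline X_v$ together with the vanishing of all minors of size $s+1$ of $[M\,|\,B]$.
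\end{lem}
\begin{proof}
These conditions are among the defining ones, because $w$ has $s$ dots. For $j\ge1$ we have
\[
r_w(i,N+j)=r_v(i,N)+\min\{j,\ i-r_v(i,N),\ n+3\}.
\]
If the minimum is $j$, the condition at this corner follows from the one at $(i,N)$ by Laplace expansion. If it is $i-r_v(i,N)$, the condition is vacuous. If it is $n+3$, then more than $n$ of the first $i$ rows are empty in $v$. Only $n$ empty rows lie above the last dot of $v$, so $r_v(i,N)=m$. In this case the condition concerns minors of size $s+1$.
\end{proof}

\subsection{Witnesses}
\begin{dfn}
Let $(x,y)$ be a free position which is not an apex. If it lies in no box, its only \emph{witness} is $(x,y)$ itself. If it lies in $\Theta_{ab}$, its witnesses are
\[
(i^+_{ab},y)\ \text{ if }y\ne j^-_{ab},\qquad\text{and}\qquad(x,j^+_{ab})\ \text{ if }x\ne i^-_{ab}.
\]
Let $\nu(x,y)$ be the smallest value of $c$ at a witness of $(x,y)$. A free position of a box is \emph{inner} if it lies neither in the first row nor in the first column of the box.
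\end{dfn}

\begin{lem}\label{lem:witness}
Let $(i,j)$ be a witness of $(x,y)$. Then $(i,j)$ lies in no box, $c(i,j)\le D$, and the corner $(i,j)$ has no dot in row $x$ or in column $y$. If $(x,y)$ lies in a box, then $\nu(x,y)>c(x,y)$.
\end{lem}
\begin{proof}
There are no free positions in $R_\infty\times C_\infty$, so there are no witnesses there either. This gives $c(i,j)\le D$. The other claims are clear when $(x,y)$ lies in no box. If $(x,y)\in\Theta_{ab}$, then $(i,j)\in R_a\times C_b$, and this block meets no other box. Its only dots are $(i^-_{ab},j^+_{ab})$ and $(i^+_{ab},j^-_{ab})$. The corner $(x,y)$ contains neither of them. The corner $(i,j)$ contains exactly one, and by the definition of a witness this dot is not in row $x$ or column $y$.
\end{proof}

\begin{lem}\label{lem:nu}
The positions $(l_a,p_b)$ and $(h_a,p_b)$ are inner positions of $\Theta_{ab}$. They have the same value of $c$ and the same value of $\nu$, and
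\[
\nu(l_a,p_b)=W(a+b-1)-\eps_{ab}.
\]
\end{lem}
\begin{proof}
Both positions are inner by construction. Row $l_a$ is empty and directly follows row $h_a$, so $c(h_a,j)=c(l_a,j)$ for all $j$. Hence the values of $c$ and $\nu$ agree.

The corner $(l_a,p_b)$ contains the dots of $W(a-1)$ plain rows and of $W(b-1)$ plain columns. It contains both dots of $R_{a'}\times C_{b'}$ for $1\le a'<a$ and $1\le b'<b$. It contains one dot of each of the blocks $R_{a'}\times C_b$ and $R_a\times C_{b'}$ for such $a'$ and $b'$, and no other dots. Therefore
\[
c(l_a,p_b)=W(a+b-2)+\gamma_{ab}.
\]
Passing to the witness $(i^+_{ab},p_b)$ adds the dots of $k_{ab}$ plain rows and the dot $(i^+_{ab},j^-_{ab})$. It adds nothing else, because a row $i^+_{ab'}$ above $i^+_{ab}$ has $b'>b$. Passing to the other witness adds at least $W+1$ dots. So $\nu(l_a,p_b)=c(l_a,p_b)+k_{ab}+1$, which is the stated value.
\end{proof}

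\section{Murphy's law}\label{sec:murphy}

\subsection{Equations on the slice}
Let $A$ be a commutative ring and let $\sigma\in\Sigma_u(A[t]/(t^m))$. Then $t\sigma$ is a well defined matrix over $A[t]/(t^{m+1})$. It lies in $\overline X_v$ if and only if for all $(i,j)$
\begin{equation}\label{eq:star}
\text{the minors of size $r_v(i,j)+1$ of the corner $(i,j)$ of $\sigma$ vanish modulo $t^{m-r_v(i,j)}$.}
\end{equation}
Let $\cS\subset J_{m-1}(\Sigma_u)$ be the closed subscheme defined by \eqref{eq:star}. Let $z_{ab}$ be the entry of $\sigma$ at the apex of $\Theta_{ab}$.

\begin{prop}\label{prop:linear}
The conditions \eqref{eq:star} are equivalent to the following ones:
\begin{enumerate}[label=(\alph*)]
\item $\sigma_{xy}\equiv0$ modulo $t^{m-\nu(x,y)}$ for every free position $(x,y)$ which is not an apex;
\item $z_{ab}\,\sigma_{xy}\equiv0$ modulo $t^{m-c(x,y)-1}$ for every inner position $(x,y)$ of every box $\Theta_{ab}$.
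\end{enumerate}
\end{prop}

We call an element of $A[t]/(t^m)$ \emph{small} if it is divisible by $t^{m-D}$. Since $m\ge2D$, the product of two small elements is zero. By Lemma~\ref{lem:witness}, condition (a) implies that all entries of $\sigma$ away from the dots and the apexes are small.

\begin{proof}
Assume \eqref{eq:star}. Let $(i,j)$ be a witness of $(x,y)$. By Lemma~\ref{lem:witness} and \eqref{eq:rv} we have $r_v(i,j)=c(i,j)$. Consider the minor on the rows and columns of the dots in the corner $(i,j)$, together with row $x$ and column $y$. If $j=y$, all these dots lie to the left of column $y$, so the entries of this column other than $\sigma_{xy}$ vanish. If $i=x$, the same holds for row $x$. By \eqref{eq:unit} the minor equals $\pm\sigma_{xy}$. This proves (a).

Now let $(x,y)$ be an inner position of $\Theta_{ab}$. Consider the minor of size $c(x,y)+2$ on the rows and columns of the dots in the corner $(x,y)$, together with the rows $i^-_{ab},x$ and the columns $j^-_{ab},y$. We expand it along row $x$. The entries of this row are small, and they vanish outside the columns $j^-_{ab}$ and $y$. The cofactor of the entry in column $j^-_{ab}$ is small, because it contains column $y$. In the cofactor of $\sigma_{xy}$, all entries of row $i^-_{ab}$ except $z_{ab}$ are small. By \eqref{eq:unit} this cofactor is $\pm z_{ab}$ plus a small element. So the minor equals $\pm z_{ab}\sigma_{xy}$. Since $r_v(x,y)=c(x,y)+1$, this proves (b).

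Conversely, assume (a) and (b). Fix a corner $(i,j)$ with $r_v(i,j)<m$; for the other corners \eqref{eq:star} is vacuous. For each dot in the corner we mark one row or column: its column if the dot is of the form $(i^+_{ab},j^-_{ab})$, and its row otherwise. In total $c(i,j)$ rows and columns are marked.

Let $(x,y)$ be a free position in the corner whose row and column are both unmarked. We claim that either it has a witness in the corner, or $(x,y)$ and $(i,j)$ lie in the same box. This is clear if $(x,y)$ lies in no box. Suppose that $(x,y)\in\Theta_{ab}$ and $(i,j)\notin\Theta_{ab}$. If $i\ge i^+_{ab}$, then column $j^-_{ab}$ is marked, so $y\ne j^-_{ab}$ and $(i^+_{ab},y)$ is a witness in the corner. Otherwise $j\ge j^+_{ab}$. Then row $i^-_{ab}$ is marked, and $(x,j^+_{ab})$ is a witness in the corner. This proves the claim.

If $(x,y)$ has a witness in the corner, then $\nu(x,y)\le c(i,j)$, so $\sigma_{xy}\equiv0$ modulo $t^{m-c(i,j)}$ by (a). Suppose first that $(i,j)$ lies in no box. Every term of a minor of size $c(i,j)+1$ has a factor whose row and column are unmarked. By the claim this factor vanishes modulo $t^{m-c(i,j)}$, as required.

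Suppose now that $(i,j)\in\Theta_{ab}$. Every term of a minor of size $c(i,j)+2$ has two such factors. Unless one of them vanishes modulo $t^{m-c(i,j)}$, both sit at free positions of $\Theta_{ab}$, in different rows and different columns. If neither position is the apex, both factors are small and their product is zero. Otherwise their product is $z_{ab}\sigma_{xy}$ for an inner position $(x,y)$ with $c(x,y)\le c(i,j)$. By (b) it vanishes modulo $t^{m-c(i,j)-1}$.
\end{proof}

Let $\cS^\circ\subset\cS$ be the open subscheme on which the coefficient of $t^{m-\nu(x,y)}$ in $\sigma_{xy}$ is invertible for all inner positions $(x,y)$ other than the $(l_a,p_b)$. Put
\[
e_{ab}=m-W(a+b-1),
\]
so that $0\le e_{ab}<m$.

\begin{cor}\label{cor:product}
On $\cS^\circ$ the entries at the positions $(l_a,p_b)$ are subject only to the conditions
\begin{equation}\label{eq:div}
\sigma_{l_ap_b}\equiv0\pmod{t^{e_{ab}+\eps_{ab}}}.
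\end{equation}
The other entries vary independently of these, over a product of copies of $\bA^1$ and $\Gm$.
\end{cor}
\begin{proof}
Let $\kappa_{ab}$ be the maximum of $\nu(x,y)-c(x,y)-1$ over the inner positions of $\Theta_{ab}$. By Lemma~\ref{lem:nu} it is attained at a position other than $(l_a,p_b)$. Hence, given (a) and the open conditions defining $\cS^\circ$, condition (b) for this box is equivalent to $z_{ab}\equiv0$ modulo $t^{\kappa_{ab}}$. Each condition now involves a single entry. By Lemma~\ref{lem:nu}, condition (a) at $(l_a,p_b)$ is \eqref{eq:div}.
\end{proof}

\subsection{The incidence scheme inside the jet scheme}

\begin{thm}\label{thm:main}
Over $\bZ[\frac1{m+1}]$ one has $J_m(\overline X_w)\rightsquigarrow\cI(\eps)$.
\end{thm}
\begin{proof}
\emph{Step 1: passing to the slice.} Since $v$ has $m$ dots, the minors of size $m+1$ of $M$ vanish on $\overline X_w$. By \eqref{eq:unit}, the matrices in the open set $\Omega$ of Lemma~\ref{lem:gauss} have rank at least $m+n$. By Lemma~\ref{lem:origin}, the jets $[M\,|\,B]$ with $M=tM'$ and $M'\in J_{m-1}(\Omega)$ therefore form an open subscheme of $J_m(\overline X_w)$.

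Write $M'=L(g)\sigma U(g)$ with $g\in J_{m-1}(\Gamma)$ and $\sigma\in J_{m-1}(\Sigma_u)$. We regard the coordinates of $g$ as polynomials of degree less than $m$, so that $L(g)$ and $U(g)$ are defined modulo $t^{m+1}$. We replace $B$ by $L(g)^{-1}B$. Then $g$ does not appear in the equations of Lemma~\ref{lem:w}, and we can split off the factor $J_{m-1}(\Gamma)$. After shrinking, we are left with the scheme of pairs $(\sigma,B)$ such that $\sigma\in\cS^\circ$ and the minors of size $s+1$ of $[t\sigma\,|\,B]$ vanish modulo $t^{m+1}$.

\emph{Step 2: the rank condition.} Let $K=\{n-2,n-1,n\}$. Let $I$ consist of the $m+n$ rows with a dot and the three rows $l_k$ with $k\in K$. So $|I|=s$. We pass to the open subscheme where the square submatrix $B_I$ is invertible. As coordinates we use $B_I\in J_m(GL_s)$ and the row vectors $\beta_a=B_{l_a}B_I^{-1}$ for $a\le n-3$. The rank condition now says that
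\begin{equation}\label{eq:rows}
\sigma_{l_a}\equiv\beta_a\,\sigma_I\pmod{t^m}\qquad\text{for }a\le n-3,
\end{equation}
where $\sigma_{l_a}$ and $\sigma_I$ denote the corresponding rows of $\sigma$. Neither $B_I$ nor the coefficient of $t^m$ in $\beta_a$ appears here, and we split them off.

Let $\beta'_a$ be the part of $\beta_a$ indexed by the rows with a dot, and let $\beta_{ak}$, $k\in K$, be its other three entries. By \eqref{eq:unit}, the equations \eqref{eq:rows} in the columns with a dot have a unique solution for $\beta'_a$. The entries of this solution are small, because the rows $l_1,\dots,l_n$ of $\sigma$ are small. The columns $p_b$ of $\sigma$ are small as well. So $\beta'_a$ does not contribute to the remaining equations, which read
\begin{equation}\label{eq:three}
\sigma_{l_ap_b}=\sum_{k\in K}\beta_{ak}\,\sigma_{l_kp_b}\qquad(a\le n-3,\ b\in[n]).
\end{equation}
We eliminate $\beta'_a$, and we use \eqref{eq:three} to eliminate $\sigma_{l_ap_b}$ for $a\le n-3$. By Corollary~\ref{cor:product} we can split off the entries of $\sigma$ away from the positions $(l_a,p_b)$. What remains is the scheme of elements $\beta_{ak}$ and $\sigma_{l_kp_b}$ of $A[t]/(t^m)$ for which \eqref{eq:div} holds for all $a,b\in[n]$, with the substitution \eqref{eq:three}.

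\emph{Step 3: leading coefficients.} For $k\in K$ condition \eqref{eq:div} says that $\sigma_{l_kp_b}=t^{e_{kb}}P_{kb}$ for a polynomial $P_{kb}$ of degree less than $m-e_{kb}$, and that
\begin{equation}\label{eq:inc1}
P_{kb}(0)=0\quad\text{if }\eps_{kb}=1.
\end{equation}
For $a\le n-3$ we divide \eqref{eq:div} by $t^{e_{nb}}$ and obtain
\begin{equation}\label{eq:cong}
\sum_{k\in K}t^{W(n-k)}\beta_{ak}P_{kb}\equiv0\pmod{t^{W(n-a)+\eps_{ab}}}.
\end{equation}
We pass to the open subscheme where the matrix $(P_{kb}(0))_{k\in K,\,b\le3}$ is invertible. There the congruences \eqref{eq:cong} with $b\le3$ imply that $t^{W(n-k)}\beta_{ak}$ is divisible by $t^{W(n-a)}$. Thus $\beta_{ak}=t^{W(k-a)}\Lambda_{ak}$ for a polynomial $\Lambda_{ak}$ of degree less than $m-W(k-a)$. Note that this bound is positive. After the substitution, the system \eqref{eq:cong} is equivalent to
\begin{equation}\label{eq:inc2}
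\sum_{k\in K}\Lambda_{ak}(0)P_{kb}(0)=0\quad\text{if }\eps_{ab}=1.
\end{equation}
Put $\pi_b=(P_{kb}(0))_{k\in K}$ for $b\in[n]$ and $\lambda_a=(\Lambda_{ak}(0))_{k\in K}$ for $a\le n-3$. Then \eqref{eq:inc1}, \eqref{eq:inc2} and the last open condition are exactly the conditions defining $\cI(\eps)$. The higher coefficients of $P_{kb}$ and $\Lambda_{ak}$ are free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trm:1}]
Choose $\eps$ as in Proposition~\ref{prop:mnev} and let $m\ge2D$. By Lemma~\ref{lem:flag} and Theorem~\ref{thm:main},
\[
J_m(X_{\widetilde w})\rightsquigarrow J_m(\overline X_w)\rightsquigarrow\cI(\eps)\rightsquigarrow Y
\]
over $\bZ[\frac1{m+1}]$.
\end{proof}

\begin{rem}\label{rem:size}
The permutation $\widetilde w$ lies in $S_d$ with $d=2N+s=3m+5n+3$, and any $m\ge8n^3+4n^2+2n$ is allowed.
\end{rem}

\section{Log resolutions}\label{sec:log}

\subsection{Strata and components of jet schemes}
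Let $k$ be an algebraically closed field, and let $f\colon\widetilde F\to F$ be a proper birational morphism of smooth varieties over $k$. We write $f_l$ for the induced map of $l$-jets. We use the lemma which underlies the change of variables formula of Kontsevich and Denef--Loeser. See \cite[Lemma~3.4]{DL99}, and \cite[Section~6]{EM09} for arbitrary characteristic.

\begin{lem}\label{lem:DL}
Let $l\ge2e$, and let $\Delta\subset J_l(\widetilde F)$ be the set of jets along which the Jacobian ideal of $f$ has order $e$. Then $\Delta$ is a union of fibres of $f_l$, and two jets in the same such fibre have the same image in $J_{l-e}(\widetilde F)$. The map $\Delta\to f_l(\Delta)$ is a piecewise trivial fibration with fibre $\bA^e$.
\end{lem}

The next proposition follows the description of contact loci by Ein, Lazarsfeld and Musta\c{t}\u{a} \cite{ELM04}.

\begin{prop}\label{prop:strata}
Let $f$ be a log resolution of $(F,X)$. Then every irreducible component $C$ of $J_m(X)$, with its reduced structure, is stably birational to a stratum.
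\end{prop}
\begin{proof}
For $l\ge m$ the projection $J_l(F)\to J_m(F)$ is a Zariski locally trivial bundle of affine spaces. So the inverse image $C_l$ of $C$ is stably birational to $C$, and it is an irreducible component of the inverse image of $J_m(X)$. The generic points of the $C_l$ define an arc $\alpha$ of $F$ over an extension field of $k$.

Every jet of a smooth variety extends to an arc which is not contained in a given proper closed subset. Hence $\alpha$ is contained in no proper closed subset of $F$. By properness it lifts to an arc $\widetilde\alpha$ of $\widetilde F$, which has a finite order $\mu_i$ along each $E_i$. We have $\sum a_i\mu_i\ge m+1$. Let $S$ be the component of $\bigcap_{\mu_i>0}E_i$ which contains the center of $\widetilde\alpha$. Put $e=\sum b_i\mu_i$ and choose $l\ge m+2e+\max_i\mu_i$.

Let $V\subset J_l(\widetilde F)$ be the variety of jets which are centered on $S$ and have order exactly $\mu_i$ along each $E_i$. It is a Zariski locally trivial bundle over a dense open subset of $S$, whose fibre is a product of copies of $\bA^1$ and $\Gm$. So $V$ is irreducible and stably birational to $S$. The image $f_l(V)$ lies over $J_m(X)$ and contains the generic point of $C_l$. Therefore $f_l(V)$ is a dense subset of $C_l$. By Lemma~\ref{lem:DL}, $V$ is a union of fibres of $f_l$ and is birational to $C_l\times\bA^e$.
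\end{proof}

\begin{proof}[Proof of Theorem~\ref{trm:2}]
We may assume that $Y$ is affine. It descends to a finite extension of the prime field. We view this model as a scheme over the prime field and spread it out to an affine scheme $Y'$ of finite type over $\bZ$. Then $Y$ is a connected component of $Y'_k$. Apply Theorem~\ref{trm:1} to $Y'$, with $m+1$ invertible in $k$. The jet scheme $J_m(X_w)_k$ then has an irreducible component which is stably birational to $Y$, and Proposition~\ref{prop:strata} gives the first claim. The second claim follows because the strata of a log resolution of $(\Fl_d,X_w)$ are smooth and proper.
\end{proof}

\begin{example}
Let $k=\bC$ and let $Y$ be an elliptic curve defined over $\mathbb Q$. Every log resolution of the corresponding pair $(\Fl_d,X_w)$ has a stratum with a nonzero holomorphic $1$-form. This stratum is not rationally connected, and it has no paving by affine spaces.
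\end{example}

\subsection{Mixed characteristic}\label{sec:mixed}
Let $R$ be a Dedekind domain, let $F$ be smooth over $R$ and let $X\subset F$ be a closed subscheme. By a \emph{log resolution over $R$} we mean a proper morphism $f\colon\widetilde F\to F$ with the following properties:
\begin{itemize}
\item $\widetilde F$ is smooth over $R$, and $f$ is birational on every fibre;
\item the inverse image of the ideal of $X$ is $\mathcal O(-\sum a_iE_i)$, where $\bigcup E_i$ is a simple normal crossings divisor relative to $R$.
\end{itemize}
No condition on the Jacobian ideal is needed below.

\begin{lem}\label{lem:lift}
Let $R$ be a complete discrete valuation ring with residue field $k$. If $(F,X)$ has a log resolution over $R$, then every $k$-point of $J_m(X)$ lifts to an $R$-point.
\end{lem}
\begin{proof}
Extend the given jet to an arc of $F_k$ whose generic point lies in the locus over which $f_k$ is an isomorphism, and outside the images of the $E_i$. This arc lifts to a morphism $\Spec k[[t]]\to\widetilde F_k$. Its orders $\mu_i$ along the $E_i$ satisfy $\sum a_i\mu_i\ge m+1$.

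Near its center choose \'etale coordinates on $\widetilde F$ over $R$ which include equations of the $E_i$ passing through that point. Along the arc these coordinates become elements of $k[[t]]$. Lift them to $R[[t]]$ coefficient by coefficient, lifting zero to zero. Since $R[[t]]$ is a complete local ring, the lifts define a morphism $\Spec R[[t]]\to\widetilde F$ which extends the arc. The equation of $E_i$ pulls back to a multiple of $t^{\mu_i}$. So the ideal of $X$ pulls back into $(t^{m+1})$, and we obtain the required $R$-point of $J_m(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trm:3}]
Starting from $1$, one reaches $p$ by $O(\log p)$ additions. If $\xi$ is the last generator in this chain, we add the relation $\xi+1=1$. This is an elementary presentation of $\bF_p$ of size $O(\log p)$. Apply Theorem~\ref{trm:1} to $Y=\Spec\bF_p$, taking $m\in\{2D,2D+1\}$ such that $p$ does not divide $m+1$. By Proposition~\ref{prop:mnev} and Remark~\ref{rem:size} we obtain $w\in S_d$ with $d=O(\log^3p)$. The scheme $J_m(X_w)$ has an open subscheme $\mathcal U$ which is isomorphic to a split torus over $\bF_p$.

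Suppose that $(\Fl_d,X_w)$ has a log resolution over a discrete valuation ring $R$ of mixed characteristic $(0,p)$. We may replace $R$ by its completion. By Lemma~\ref{lem:lift}, a point of $\mathcal U$ with values in the residue field lifts to a morphism $\Spec R\to J_m(X_w)$. Since $\mathcal U$ is open and $R$ is local, this morphism factors through $\mathcal U$. Hence $p=0$ in $R$, which is a contradiction.
\end{proof}

\begin{rem}
The arguments of this section use only the jet schemes of $X_w$, so they apply to every closed embedding of $X_w$ into a smooth proper ambient space. A Schubert variety of a Levi subgroup is also a Schubert variety of the whole group. Hence the three theorems hold for the flag varieties of types $B$, $C$ and $D$ as well.
\end{rem}

\end{document}
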